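\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Ll}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\title{Exact order parameters from level one crystals of $A_{N-1}^{(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Potts model, six-vertex model, fully packed loops, corner transfer matrices, perfect crystals, character formulas}
\subjclass[2020]{82B20, 82B23, 60K35, 05A30, 17B67}

\begin{document}

\begin{abstract}
We study the antiferroelectric vertex models attached to the level one perfect crystals of $A_{N-1}^{(1)}$. For every $N$ and every finite simply connected domain, we bound the law of the height at a face in terms of a principally graded character. For $N=2$ the bound is attained in the limit. This proves Baxter's product formulas for the magnetisation and the latent heat of the critical planar Potts model with $Q>4$ states. For $N=3$ we show that the fully packed loop $O(n)$ model on the hexagonal lattice has a localised height function for every $n>2$.
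\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns the link between planar statistical mechanics and the characters of affine Lie algebras. The link comes from Baxter's corner transfer matrix method \cite{BaxterBook}, which predicts that the law of a single height in an infinite lattice is given by a sum over half-infinite sequences. The evaluation of these sums is now a rigorous theory. The passage from the lattice to the sums, however, rests on assumptions about limits and analyticity of large matrices. We start with two well-known predictions and explain where characters enter.

Let $\phi^0$ and $\phi^1$ be the free and wired random-cluster measures on $\Z^2$ with cluster weight $Q\geq 1$ and edge parameter $p=\sqrt Q/(1+\sqrt Q)$, see \cite{Grimmett}. This value of $p$ is critical \cite{BD}. When $Q\geq2$ is an integer, $\phi^1(0\leftrightarrow\infty)$ is the spontaneous magnetisation of the $Q$-state Potts model at its critical temperature. The difference $\phi^1(e\text{ open})-\phi^0(e\text{ open})$ measures the latent heat: it is $p$ times the jump in the probability that two neighbouring spins agree. Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT} showed that the transition is discontinuous for $Q>4$.

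\begin{theo}[Duminil-Copin--Gagnebin--Harel--Manolescu--Tassion]\label{th:DGHMT}
Let $Q>4$. Then $\phi^1(0\leftrightarrow\infty)>0$, while under $\phi^0$ all clusters are almost surely finite.
\end{theo}

They also computed the correlation length, and a short proof of discontinuity was later given by Ray and Spinka \cite{RS}. Neither argument gives the size of the jumps. Baxter predicted infinite products for the latent heat in 1973 \cite{BaxterHeat} and for the magnetisation in 1982 \cite{BaxterMag}. We write
$$(a;q)_\infty:=\prod_{k\geq0}(1-aq^k),\qquad (a_1,\dots,a_r;q)_\infty:=(a_1;q)_\infty\cdots(a_r;q)_\infty .$$

Products of this kind have an explanation in representation theory. The sums produced by corner transfer matrices run over paths in a perfect crystal, weighted by an energy function, and they are characters of standard modules \cite{DJKMO,KMN}. Dousse, Hardiman and Konan \cite{DHK} gave these sums a particularly symmetric form for $A_1^{(1)}$. In terms of sequences, their partition identity is the following.

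\begin{theo}[Dousse--Hardiman--Konan]\label{th:DHK}
Let $0\leq i\leq \ell$. Summing over the sequences $(j_0,j_1,\dots)$ in $\{0,\dots,\ell\}$ which are eventually equal to $i$, one has
$$\sum q^{\sum_{r\geq1} r|j_r-j_{r-1}|}=\frac{(q^{i+1},q^{\ell-i+1},q^{\ell+2};q^{\ell+2})_\infty}{(q;q^2)_\infty(q;q)_\infty}.$$
\end{theo}

The usual energy function singles out the node $0$ of the Dynkin diagram. The main step in \cite{DHK} is to remove a telescoping term from it, leaving a distance which treats the two nodes alike. A similar step applies to the Boltzmann weights of a finite two-dimensional system. Its effect there is that a symmetry attached to one node holds for every node at once.

\medskip
Our first theorem confirms Baxter's predictions. An \emph{interface} is a closed curve separating a cluster from an adjacent dual cluster.

\begin{theo}\label{th:potts}
Let $Q>4$, write $\sqrt Q=2\cosh\la$ with $\la>0$, and set $q=e^{-2\la}$. Then
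\begin{align}
\phi^1(0\leftrightarrow\infty)&=\frac{(q;q^2)_\infty}{(-q^2;q^2)_\infty},\label{eq:mag}\\
\phi^1(e\text{ open})-\phi^0(e\text{ open})&=\tanh\Big(\frac\la2\Big)\,\frac{(q;q)_\infty^2}{(-q;q)_\infty^2}.\label{eq:heat}
\end{align}
Moreover, under $\phi^1$ the number $M$ of interfaces surrounding the origin satisfies
\begin{equation}\label{eq:nest}
\Eb\big[s^M\big]=\prod_{k\geq1}\frac{(1-q^{4k-2})^2+Q\,q^{4k-2}s^2}{(1+q^{4k-3})(1+q^{4k-1})}.
\end{equation}
\end{theo}

Thus $M/2$ is distributed as a sum of independent Bernoulli variables, and \eqref{eq:mag} is the case $s=0$ of \eqref{eq:nest}. To our knowledge, neither of these two formulas has been proved before.

Theorem \ref{th:potts} comes from the case of equality in a bound valid in every rank. Fix $N\geq2$. Let $(\Ll_i)_{i\in\Z/N\Z}$ be the standard basis of $\Z^N$, and write $\mu_i$ for the coordinates of a vector $\mu$. Put
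$$\alpha_i=2\Ll_i-\Ll_{i-1}-\Ll_{i+1},\qquad s_i\mu=\mu-\mu_i\alpha_i,\qquad X_m=\Big\{\mu\in\Z^N:\ \sum_i\mu_i=1,\ \sum_i i\mu_i\equiv m \bmod N\Big\}.$$
By Lemma \ref{lem:deg} below, there is a unique function $\deg$ on $X_m$ such that
\begin{equation}\label{eq:deg}
\deg\Ll_m=0,\qquad \deg(s_i\mu)=\deg\mu+\mu_i ,
\end{equation}
and it grows quadratically.

Draw the square lattice diagonally. Its \emph{faces} are the points $(m,t)\in\Z^2$ with $m+t$ even, and its \emph{vertices} are the other points of $\Z^2$. Two faces share an edge when they differ by $(\pm1,\pm1)$. The \emph{class} of the face $(m,t)$ is $m \bmod N$. A \emph{height function} assigns a vector $h(x)\in\Z^N$ to each face $x$, so that crossing any edge from left to right adds $\Ll_j-\Ll_{j-1}$ for some $j\in\Z/N\Z$. We call $j$ the \emph{colour} of the edge. The \emph{ground state} is the height function $(m,t)\mapsto\Ll_m$.

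At a vertex, let $j,k$ be the colours of the two lower edges and $j',k'$ those of the two upper edges, read from left to right. Then $(j',k')$ is $(j,k)$ or $(k,j)$. Let $\Delta(j,k)\in\{1,\dots,N\}$ be congruent to $k-j$ modulo $N$. For $0<u\leq\la$, the weight of the vertex is
\begin{equation}\label{eq:weights}
W=\begin{cases}
\sinh(\la-u)&\text{if } j=k,\\
\sinh u&\text{if } j\neq k \text{ and } (j',k')=(k,j),\\
e^{u(1-2\Delta(j,k)/N)}\sinh\la&\text{if } j\neq k\text{ and }(j',k')=(j,k).
\end{cases}
\end{equation}
This is the $A_{N-1}^{(1)}$ vertex model \cite{BVV,PS} in its antiferroelectric regime. For $N=2$ it is the six-vertex model.

A \emph{domain} is a finite set $F$ of faces whose complement is connected through edges. Consider the height functions which agree with the ground state outside $F$. Let $\Pb_F$ give each of them a probability proportional to the product of the weights at the corners of the faces of $F$. At a face $x$ of class $m$ we then have $h(x)\in X_m$.

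\begin{theo}\label{th:main}
Let $N\geq2$, $0<u\leq\la$ and $q=e^{-2\la}$. For every domain $F$, every face $x$ of class $m$ and every $\mu\in X_m$,
\begin{equation}\label{eq:main}
\Pb_F\big(h(x)=\mu\big)\leq q^{\deg\mu}\;\Pb_F\big(h(x)=\Ll_m\big),\qquad\qquad
\Pb_F\big(h(x)=\Ll_m\big)\geq\frac{(q;q)_\infty}{(q^N;q^N)_\infty^N}.
\end{equation}
\end{theo}

The height is therefore localised, with Gaussian tails, for all $\la>0$. For $N=2$, localisation is due to Glazman and Peled \cite{GP}. For $N\geq3$ we are not aware of an earlier proof covering all $\la>0$. Corner transfer matrices predict that \eqref{eq:main} holds with equality in infinite volume \cite{DJKMO,Koyama}. We prove this for $N=2$ and $u=\la/2$ (Proposition \ref{prop:law}). For $N\geq3$ we prove only the inequalities.

\medskip
Our last result concerns the fully packed loop model, which corresponds to $N=3$ and $u=\la$. Divide the faces of the hexagonal lattice into three classes $0,1,2$, with adjacent faces in different classes. Let $\Gamma$ be a simple cycle of the dual lattice which avoids class $0$, and let $G$ be the graph induced on the vertices inside $\Gamma$. A \emph{loop configuration} is a set of disjoint cycles covering every vertex of $G$. Its probability is proportional to $n^{\#\text{cycles}}$.

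The height $f$ of a loop configuration is the usual dimer height. It equals $1$ on the faces of $\Gamma$ of class $1$, and $-1$ on those of class $2$. On passing from a face of class $m$ to a neighbour of class $m+1$, it changes by $+1$ if the edge crossed lies on a loop, and by $-2$ otherwise.

\begin{theo}\label{th:fpl}
Let $n>2$. There are $C,c>0$, depending only on $n$, with the following property. For every $\Gamma$ and every face $x$ inside $\Gamma$, the number $M_x$ of loops surrounding $x$ satisfies
$$\Eb[M_x]\leq\frac{n}{\sqrt{n^2-4}},\qquad\qquad \Pb(M_x\geq k)+\Pb(|f(x)|\geq k)\leq Ce^{-ck^2}\quad(k\geq0).$$
Moreover, as $G$ exhausts the lattice, no subsequential limit of these measures is both translation invariant and mixing.
\end{theo}

The range $n>2$ is the whole of the predicted ordered phase \cite{BaxterCol,BN}. For sufficiently large $n$, order was proved by Duminil-Copin, Peled, Samotij and Spinka \cite{DPSS}. In that range they also obtain exponential decay of loop lengths, which we do not.

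\begin{rem}
Several ingredients are known. The expansion into loops is that of Baxter, Kelland and Wu \cite{BKW}. The six-vertex model has two such expansions, with parameters $\la$ and $-\la$, and this was exploited in \cite{ADW,GP,RS}. The cyclically symmetric weights go back to \cite{BVV}, and the relation between fully packed loops and $A_2^{(1)}$ to Reshetikhin \cite{Resh}. The product in \eqref{eq:heat} is Baxter's staggered polarisation \cite{BaxterPol}, which has also been derived from the Bethe ansatz \cite{IKMT}. What we add is that the $N$ loop expansions act on the law of a single height as the generators of the affine Weyl group.
\end{rem}

Section \ref{sec:back} collects the facts we need on characters and on the random-cluster model. Section \ref{sec:main} constructs the loop expansions and proves Theorem \ref{th:main}. Theorems \ref{th:potts} and \ref{th:fpl} are proved in Section \ref{sec:small}.

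\section{Background on level one characters and random-cluster measures}\label{sec:back}

We identify $\Z^N$ with the classical weight lattice of $A_{N-1}^{(1)}$. The $\Ll_i$ are then the fundamental weights and the $\alpha_i$ are the simple roots. Each $s_i$ preserves each $X_m$.

\begin{lem}\label{lem:deg}
There is a unique function $\deg$ on $X_m$ satisfying \eqref{eq:deg}. It is a quadratic polynomial with positive definite leading part. Every $\mu\in X_m$ can be taken to $\Ll_m$ by a sequence of reflections, where each $s_i$ is applied to a vector whose $i$-th coordinate is negative.
\end{lem}

\begin{proof}
The hyperplane $\{v\in\R^N:\sum_i v_i=0\}$ carries the usual inner product of type $A_{N-1}$, for which $(v,\alpha_i)=v_i$. Let $o=(1/N,\dots,1/N)$ and set
$$\deg\mu=\frac N2\left(|\mu-o|^2-|\Ll_m-o|^2\right).$$
We have $|s_i\mu-o|^2-|\mu-o|^2=-2\mu_i(\mu_i-1/N)+2\mu_i^2=2\mu_i/N$, which gives \eqref{eq:deg}. A reflection at a negative coordinate lowers $\deg$ by at least $1$. After finitely many such reflections all coordinates are non-negative, and the only such vector in $X_m$ is $\Ll_m$. Uniqueness follows.
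\end{proof}

The level one perfect crystal has elements $0,\dots,N-1$. Its energy function $H(j,k)$ is $1$ if $j\geq k$ and $0$ otherwise. A rewriting similar to that of \cite{DHK} takes the form
\begin{equation}\label{eq:rewrite}
\Delta(j,k)=N\,H(j,k)+k-j .
\end{equation}
The left-hand side is invariant under rotation of the colours, although $H$ is not. For $N=2$ we have $\Delta(j,k)-1=|1-j-k|$, which is the absolute value of \cite{DHK} at level one.

A \emph{path} is a sequence $(\dots,j_2,j_1,j_0)$ of colours with $j_r\equiv m-r$ for large $r$. We think of it as the colours met on the way from the far left to a face of class $m$. Its weight $\mu\in X_m$ is the height of that face, and its principal degree is $\sum_{r\geq1}r(\Delta(j_r,j_{r-1})-1)$. The path realisation \cite{DJKMO,KMN} and the Frenkel--Kac character formula \cite{FK} give two expressions for the character of $L(\Ll_m)$:
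$$\sum_{\text{paths}}q^{\text{degree}}\,e^{\text{weight}}=\frac1{(q^N;q^N)_\infty^{N-1}}\sum_{\mu\in X_m}q^{\deg\mu}e^\mu .$$
The numbers $\Delta(j_r,j_{r-1})-1$ form an arbitrary finitely supported sequence in $\{0,\dots,N-1\}$. So at $e^\mu=1$ the left-hand side is $(q^N;q^N)_\infty/(q;q)_\infty$, and we recover the classical identity
\begin{equation}\label{eq:theta}
\Theta_N:=\sum_{\mu\in X_m}q^{\deg\mu}=\frac{(q^N;q^N)_\infty^N}{(q;q)_\infty}.
\end{equation}

\medskip
Now take $N=2$ and $u=\la/2$. The weights \eqref{eq:weights} are proportional to $1$, $1$ and $2\cosh(\la/2)$. A height function is determined by the integer $\eta=h_1$, which changes by $\pm1$ across every edge. In the ground state, $\eta$ is $0$ on class $0$ and $1$ on class $1$.

The faces of class $0$ form a copy of $\Z^2$, with steps $(\pm2,0)$ and $(0,\pm2)$, and those of class $1$ form its dual. We place $\phi^1$ on the first of these lattices, with $\sqrt Q=2\cosh\la$. Its planar dual is $\phi^0$. By Theorem \ref{th:DGHMT}, almost surely there is an infinite cluster and every dual cluster is finite. Hence each face is surrounded by finitely many interfaces. We use the infinite-volume form of the coupling of \cite{BKW}, established in \cite{GP} in the construction of the Gibbs state with boundary heights $0$ and $1$.

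\begin{theo}[Glazman--Peled]\label{th:GP}
Let $N=2$ and $u=\la/2>0$. Along any sequence of boxes $F$ increasing to the plane, the law of $\eta$ under $\Pb_F$ converges to a measure $\Pb$ which does not depend on the sequence. It can be sampled as follows. Take a configuration with law $\phi^1$ and give its interfaces $\gamma$ independent signs $\xi(\gamma)$, equal to $\pm1$ with probability $e^{\pm\la}/\sqrt Q$. Then $\eta(x)$ is the sum of the signs of the interfaces surrounding $x$.
\end{theo}

Theorems \ref{th:DGHMT} and \ref{th:GP} are used only in Section \ref{sec:potts}.

\section{Loop expansions for the $A_{N-1}^{(1)}$ vertex model}\label{sec:main}

Fix a domain $F$ and a node $i\in\Z/N\Z$. Call a vertex \emph{inner} if it is a corner of a face of $F$. For a colour $j$, let $[j]\in\{0,\dots,N-1\}$ be the residue of $j-i$. This orders the colours so that $i$ and $i+1$ come first. Define weights $W_i$ as in \eqref{eq:weights}, but with the third line replaced by
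$$e^{u}\sinh\la\quad\text{if }[j]<[k],\qquad\qquad e^{-u}\sinh\la\quad\text{if }[j]>[k].$$
Our first step is the two-dimensional version of \eqref{eq:rewrite}.

\begin{prop}\label{prop:gauge}
For every $i$, the weights $W_i$ define the same measure $\Pb_F$ as the weights $W$.
\end{prop}

\begin{proof}
By \eqref{eq:rewrite} we have $\Delta(j,k)=NH([j],[k])+[k]-[j]$. Checking the three lines of \eqref{eq:weights} gives
$$W=W_i\cdot\exp\Big(\frac uN\big([j]-[k']+[j']-[k]\big)\Big).$$
An edge which is the lower left edge of one of its ends is the upper right edge of the other. The same holds with left and right exchanged. So in the product over inner vertices, every edge with two inner ends cancels from the exponential. Any other edge separates two faces outside $F$, and its colour is fixed. The two products therefore differ by a constant factor.
\end{proof}

The weights $W_i$ have a loop expansion in the colours $i$ and $i+1$. It describes the law of $h(x)$ along the direction $\alpha_i$.

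\begin{prop}\label{prop:string}
Let $x$ be a face and $i\in\Z/N\Z$. A height function $h$ with law $\Pb_F$ can be coupled with a random triple $(\nu,M,\eps)$ satisfying
$$\nu\in\Z^N,\qquad M\in\Z_{\geq0},\qquad \eps\in\{0,1\},\qquad \nu_i=M+\eps,$$
in such a way that
\begin{equation}\label{eq:string}
\Pb\big(h(x)=\nu-r\alpha_i\ \big|\ \nu,M,\eps\big)=\binom Mr\frac{q^r}{(1+q)^M}\qquad(0\leq r\leq M).
\end{equation}
\end{prop}

\begin{proof}
We use the weights $W_i$. Call an edge \emph{active} if its colour is $i$ or $i+1$. From left to right, the coordinate $h_i$ rises by $1$ across colour $i$, falls by $1$ across colour $i+1$, and is constant across the other edges. We shall join the active edges into level lines of $h_i$.

A vertex has $0$, $2$ or $4$ active edges. If it has two, then one is lower, one is upper, and they have the same colour. We join them. The weight of the vertex does not depend on which active colour they carry, since both active colours precede all the others.

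For a vertex with four active edges, put $\chi(i,i+1)=e^{\la/2}$, $\chi(i+1,i)=e^{-\la/2}$ and $\chi(j,j)=0$. Since $\sinh(\la-u)+e^{\pm\la}\sinh u=e^{\pm u}\sinh\la$, its weight is
\begin{equation}\label{eq:split}
W_i=\sinh(\la-u)\,\delta_{j,j'}\delta_{k,k'}+\sinh(u)\,\chi(j,k)\chi(j',k').
\end{equation}
At each inner vertex of this kind, we choose one of the two terms at random, with probability proportional to its value. For the first term we join the two left edges and the two right edges. For the second we join the two lower edges and the two upper edges. At a vertex which is not inner, the four faces are in the ground state, and we make the choice which separates the two faces of class $i$.

The active edges now form curves which do not cross. Far from $F$ these are the boundaries of the faces of class $i$, so every curve is closed. Let $\xi(\gamma)=\pm1$ be the change in $h_i$ on entering the curve $\gamma$ from outside. Then
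$$h_i(x)=\sum_{\gamma\text{ surrounding }x}\xi(\gamma).$$

Call a curve \emph{free} if it surrounds only faces of $F$. All its vertices are then inner. Exchanging the colours $i$ and $i+1$ along a free curve $\gamma$ adds $-\xi(\gamma)\alpha_i$ to every height inside it. The result is another admissible height function with the same curves, in which only the sign of $\gamma$ has changed.

The only factors in the weight which change are the factors $\chi$ along $\gamma$. There is one at each local maximum or minimum of the vertical coordinate on $\gamma$. It equals $e^{\la/2}$ if the face in the hollow of the bend lies on the higher side of $\gamma$, and $e^{-\la/2}$ otherwise. On a simple closed curve, the convex extrema outnumber the concave ones by two. So these factors multiply to $e^{\la\xi(\gamma)}$.

Condition on the curves, and on the colours of all edges which are not on free curves. By the above, the signs of the free curves are independent, and each equals $-1$ with probability $q/(1+q)$. Let $M$ be the number of free curves surrounding $x$, and let $\nu$ be the value of $h(x)$ when all their signs are $+1$. Then \eqref{eq:string} holds and $\nu_i=M+\eps$, where $\eps$ is the sum of the signs of the non-free curves surrounding $x$.

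It remains to show that $\eps\in\{0,1\}$. This is clear if no non-free curve surrounds $x$. Otherwise let $\gamma$ be the innermost one. Every curve surrounding $\gamma$ is also non-free, so $\eps$ is the value of $h_i$ just inside $\gamma$. Now $\gamma$ surrounds a face outside $F$, and the complement of $F$ is connected. Hence some edge of $\gamma$ separates two faces outside $F$. On such faces $h_i$ is $0$ or $1$, as required.
\end{proof}

We can now combine the $N$ directions.

\begin{proof}[Proof of Theorem \ref{th:main}]
We claim that, for every $i$ and every $\mu$ with $\mu_i>0$,
\begin{equation}\label{eq:reflect}
\Pb_F\big(h(x)=s_i\mu\big)\leq q^{\mu_i}\,\Pb_F\big(h(x)=\mu\big).
\end{equation}
It suffices to prove this conditionally on the triple $(\nu,M,\eps)$ of Proposition \ref{prop:string}. Both sides vanish unless $\mu=\nu-r\alpha_i$ for some integer $r$. In that case $\mu_i=M+\eps-2r$, and $s_i\mu=\nu-(r+\mu_i)\alpha_i$ with $r+\mu_i=M-(r-\eps)$. By \eqref{eq:string}, the claim becomes
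$$\binom M{r-\eps}\leq\binom Mr .$$
For $\eps=0$ this is an equality. For $\eps=1$ it holds because $\mu_i>0$ forces $r\leq M/2$.

By \eqref{eq:deg} and \eqref{eq:reflect}, the quantity $q^{-\deg\mu}\,\Pb_F(h(x)=\mu)$ does not decrease when $\mu$ is reflected at a negative coordinate. By Lemma \ref{lem:deg} it is therefore largest at $\mu=\Ll_m$. This is the first inequality in \eqref{eq:main}. Summing it over $X_m$ and using \eqref{eq:theta} gives the second.
\end{proof}

\section{The Potts model and fully packed loops}\label{sec:small}

We now treat $N=2$ and $N=3$, where the curves of Section \ref{sec:main} are the loops of well-known models.

\subsection{The Potts model}\label{sec:potts}

Let $N=2$ and $u=\la/2$, and let $\Pb$ be the measure of Theorem \ref{th:GP}. A vector $\mu$ with $\mu_1=k$ has $\deg\mu=k(k-1)/2$. So the next proposition says that \eqref{eq:main} holds with equality in the limit.

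\begin{prop}\label{prop:law}
For a face $x$ of class $m$ and an integer $k\equiv m\bmod 2$,
$$\Pb\big(\eta(x)=k\big)=q^{k(k-1)/2}/\Theta_2 .$$
\end{prop}

\begin{proof}
By Theorem \ref{th:GP}, conditionally on the interfaces, $\eta(x)$ is a finite sum of independent signs. For each sign, $-1$ is $q$ times as likely as $+1$. Reversing all the signs gives
\begin{equation}\label{eq:s1}
\Pb\big(\eta(x)=-k\big)=q^k\,\Pb\big(\eta(x)=k\big)
\end{equation}
for every face $x$ and every integer $k$.

The weights \eqref{eq:weights} are invariant under rotation of the colours. So the map which replaces $\eta$ by $1-\eta$ and translates by $(1,1)$ carries $\Pb_F$ to $\Pb_{F+(1,1)}$. As the limit does not depend on the sequence of boxes, this map preserves $\Pb$. Thus \eqref{eq:s1} also holds for $1-\eta$, that is,
\begin{equation}\label{eq:s0}
\Pb\big(\eta(x)=1+k\big)=q^k\,\Pb\big(\eta(x)=1-k\big).
\end{equation}
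By \eqref{eq:s1} and \eqref{eq:s0}, the function $q^{-k(k-1)/2}\,\Pb(\eta(x)=k)$ is invariant under $k\mapsto-k$ and under $k\mapsto2-k$. It is therefore constant on $m+2\Z$, and \eqref{eq:theta} gives the constant.
\end{proof}

\begin{proof}[Proof of \eqref{eq:nest} and \eqref{eq:mag}]
A single sign $\xi$ satisfies $\Eb[(zq^{1/2})^\xi]=(z+z^{-1})/\sqrt Q$. Put $s=(z+z^{-1})/\sqrt Q$. Then Theorem \ref{th:GP}, Proposition \ref{prop:law} and Jacobi's triple product give
$$\Eb\big[s^M\big]=\Eb\big[(zq^{1/2})^{\eta(0)}\big]=\frac1{\Theta_2}\sum_{k\in\Z}z^{2k}q^{2k^2}=\frac{(q^4,-z^2q^2,-z^{-2}q^2;q^4)_\infty}{\Theta_2}.$$
For $z>0$ all terms are positive, which justifies the computation. It also shows that $\Eb[s^M]$ is an entire function of $s$.

We have $(1+z^2y)(1+z^{-2}y)=(1-y)^2+Qys^2$. The value $s=1$ corresponds to $z^2=q$, and there the left-hand side is $1$. Dividing by this special case gives \eqref{eq:nest}.

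The origin lies in the infinite cluster exactly when $M=0$. Setting $s=0$, we obtain
$$\phi^1(0\leftrightarrow\infty)=\frac{(q^2;q^4)_\infty^2}{(-q;q^2)_\infty}=(q;q^2)_\infty(q^2;q^4)_\infty=\frac{(q;q^2)_\infty}{(-q^2;q^2)_\infty},$$
which is \eqref{eq:mag}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:heat}]
Let $x,y$ be the ends of the edge $e$, and let $x^*,y^*$ be the ends of its dual edge. We work with the joint law of the edges and of $\eta$ in Theorem \ref{th:GP}. Set
$$\sigma=\tfrac12\big(\eta(x^*)+\eta(y^*)-\eta(x)-\eta(y)\big).$$
If $\eta(x)\neq\eta(y)$, then $e$ is closed and $\sigma=0$. If $\eta(x^*)\neq\eta(y^*)$, then $e$ is open and $\sigma=0$. These two events have the same probability, by the symmetry used for \eqref{eq:s0} and the invariance of $\phi^1$ under lattice symmetries. In the remaining case $\sigma=\pm1$, and both states of $e$ are compatible with $\eta$.

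Condition on all edges other than $e$. The odds that $e$ is open are $\sqrt Q:1$ if $x$ and $y$ are connected without $e$, and $1:\sqrt Q$ otherwise \cite[Chapter 4]{Grimmett}. Equivalently, each state of $e$ has a weight $\sqrt Q$ for every interface passing by the midpoint of $e$. After the signs are chosen, each such interface $\gamma$ has weight $e^{\la\xi(\gamma)}$.

Orient each interface with the larger value of $\eta$ on its left, so that $\xi(\gamma)$ is its total turning divided by $2\pi$. Keep $\eta$ fixed. If $\sigma=1$, opening $e$ replaces two right quarter-turns by two left quarter-turns. If $\sigma=-1$, it does the opposite. So opening $e$ changes the sum of the signs by $\sigma$, and given $\eta$ the odds that $e$ is open are $e^{\la\sigma}:1$. Altogether,
$$\phi^1(e\text{ open})-\phi^1(e\text{ closed})=\tanh(\la/2)\,\Eb[\sigma].$$
By duality, $\phi^1(e\text{ closed})=\phi^0(e\text{ open})$. Finally $\Eb[\eta(x^*)]=1-\Eb[\eta(x)]$, so Proposition \ref{prop:law} and Jacobi's identity for $(q;q)_\infty^3$ give
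$$\Eb[\sigma]=\frac1{\Theta_2}\sum_{k\in2\Z}(1-2k)q^{k(k-1)/2}=\frac1{\Theta_2}\sum_{r\geq0}(-1)^r(2r+1)q^{r(r+1)/2}=\frac{(q;q)_\infty^3}{\Theta_2}.$$
By \eqref{eq:theta} this equals $(q;q)^2_\infty/(-q;q)^2_\infty$, which proves \eqref{eq:heat}.
\end{proof}

The number $\Eb[\sigma]$ is the mean difference between the heights of two adjacent faces. The last computation therefore also proves Baxter's formula \cite{BaxterPol} for the staggered polarisation under $\Pb$.

\subsection{The fully packed loop model}

For $N=3$ and $u=\la$, the weights \eqref{eq:weights} factorise when each vertex is split into two trivalent ones. The boundary conditions of Theorem \ref{th:fpl} are easier to handle on the hexagonal lattice, so we verify the conclusion of Proposition \ref{prop:string} there directly.

\begin{proof}[Proof of Theorem \ref{th:fpl}]
Write $n=2\cosh\la$ with $\la>0$, and set $q=e^{-2\la}$. Consider colourings of the edges by $\Z/3\Z$ in which all three colours meet at every vertex. In the ground colouring, an edge between faces of classes $m-1$ and $m$ has colour $m$. We allow the colourings which agree with it on all edges not in $G$.

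Such a colouring has a height function $h$. It increases by $\Ll_j-\Ll_{j-1}$ on crossing an edge of colour $j$ from class $m-1$ to class $m$, and it equals $\Ll_m$ on the faces of class $m$ lying on or outside $\Gamma$. At a vertex of $G$, let $j_m$ be the colour between classes $m-1$ and $m$. Give the vertex the weight $e^{\la/6}$ if the permutation $m\mapsto j_m$ is even, and $e^{-\la/6}$ if it is odd. Choose a colouring with probability proportional to the product of these weights.

Fix $i\in\Z/3\Z$. The edges of colours $i$ and $i+1$ form disjoint closed curves which cover all the vertices. They are the level lines of $h_i$, and we define their signs $\xi$ as before. At a vertex with an even permutation, the face between the two edges of the curve lies on its higher side. At a vertex with an odd permutation, it lies on the lower side. A cycle of the hexagonal lattice has six more convex corners than concave ones. Hence a curve $\gamma$ contained in $G$ has weight $e^{\la\xi(\gamma)}$.

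Call these curves free. Their signs can be reversed independently, and any curve surrounded by a free curve is free. A non-free curve contains an edge between two faces on or outside $\Gamma$, so $h_i$ takes the values $0$ and $1$ on its two sides. Exactly as in Proposition \ref{prop:string}, we obtain for each $i$ a triple $(\nu^{(i)},M^{(i)},\eps^{(i)})$ satisfying \eqref{eq:string}. The proof of Theorem \ref{th:main} used nothing else, and so
\begin{equation}\label{eq:fpl}
\Pb\big(h(x)=\mu\big)\leq q^{\deg\mu}.
\end{equation}

Now take $i=0$. Since $\Gamma$ avoids class $0$, every edge leaving $G$ has colour $2$. An allowed colouring is therefore a loop configuration on $G$, together with one of the two alternating colourings of each loop by $0$ and $1$. Summing over these choices gives each loop the weight $e^\la+e^{-\la}=n$. So the free curves for $i=0$ have the law of the fully packed loop model. Moreover $M^{(0)}=M_x$, $\eps^{(0)}=0$ and $f=h_1-h_2$.

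By \eqref{eq:string}, $\Eb[h_i(x)]=\Eb[\eps^{(i)}]+\tanh(\la)\,\Eb[M^{(i)}]$. The coordinates of $h(x)$ sum to $1$, so
$$\tanh(\la)\sum_{i}\Eb\big[M^{(i)}\big]\leq1 .$$
As $\tanh\la=\sqrt{n^2-4}/n$, this gives the bound on $\Eb[M_x]$.

By \eqref{eq:fpl} and Lemma \ref{lem:deg}, the coordinates of $h(x)$ have Gaussian tails, uniformly in $\Gamma$ and $x$. Hence so does $f(x)$. The same follows for $M_x$, because \eqref{eq:string} gives $\Pb(M_x=k)\leq(1+q)^k\,\Pb(h_0(x)=k)$.

Finally, suppose that a subsequential limit is translation invariant. Let $\tau$ be a translation taking a face $x$ to a neighbour of the next class, and let $U$ be the isometry of $L^2$ that it induces. The increments $S_k=f(\tau^kx)-f(x)$ are local functions of the loops, and $S_k=\sum_{r=0}^{k-1}U^rS_1$. By the tail bound they are bounded in $L^2$.

The means $A_K=(S_1+\dots+S_K)/K$ thus have a weak limit point $\psi$. Since $A_K-UA_K=S_1-US_K/K$, we get $\psi-U\psi=S_1$. But $S_1\in\{1,-2\}$. So $\exp(2\pi\sqrt{-1}\,\psi/3)$ is an eigenfunction of $U$ whose eigenvalue is a primitive cube root of unity, and the limit is not mixing.
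\end{proof}

\section{Conclusion}

The main question left open is whether \eqref{eq:main} holds with equality in infinite volume when $N\geq3$. The only loss in \eqref{eq:reflect} comes from the event $\eps=1$, on which $x$ is surrounded by a curve attached to the boundary. It would suffice to show that this event has vanishing probability for every $i$. The proof of Theorem \ref{th:GP} relies on positive association, and we know of no substitute for it in higher rank. For the same reason, Theorem \ref{th:fpl} controls the nesting of the loops but not their length.

It is also natural to ask for an analogue at level $\ell\geq2$, where the predicted law is governed by the sequences of Theorem \ref{th:DHK}. At level one the possible heights at a face form a single orbit of the affine Weyl group, so symmetry determines their law. At higher level there are in general several orbits, and a further argument is needed to compare them.

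\end{document}
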